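\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Foliations for continuous closed $(1,1)$-forms]
{Foliations and Laminar Currents for Continuous Closed $(1,1)$-Forms of Constant Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a closed real $(1,1)$-form with continuous coefficients and constant rank $r$ on a domain in $\C^n$. No positivity is assumed. We prove that $\ker T$ is tangent to a unique foliation by complex submanifolds, and that $T^r$ is an integral of plaques against an explicit transverse measure. The kernel has modulus of continuity $o(t\log(1/t))$. If $T=\ddc u$ with $u\in C^2$, the kernel and the foliation are of class $C^1$. Both regularity statements are optimal. As an application, every $C^2$ real hypersurface of constant Levi rank has a $C^1$ Levi foliation.
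\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a real function on a domain $\Omega\subset\C^n$ such that
\begin{equation}\label{eq:ma}
 (\ddc u)^{r+1}=0,\qquad (\ddc u)^r\ne0
\end{equation}
at every point. The Levi form $T=\ddc u$ then has rank $r$, and its kernel is a field of complex $(n-r)$-planes. For $u\in C^3$, Bedford and Kalka \cite{BK} deduced from the Frobenius theorem that this field is integrable. The signature of $T$ plays no role in that argument. The analogous theorem for real hypersurfaces is due to Sommer \cite{So} and Freeman \cite{Fr}.

Dujardin and Guedj \cite[Question~3.17]{DG} asked what remains true for $C^2$ maximal plurisubharmonic functions. Kruzhilin had treated rotationally symmetric potentials (see \cite{YY}). Yang and You \cite{YY} recently settled the case of a plurisubharmonic $u\in C^2$ with $n=2$ and $r=1$: there is a bi-Lipschitz foliation, and $T$ is uniformly laminar. In the opposite direction, Dujardin \cite{Du} found maximal potentials that are $C^{1,\alpha}$ for all $\alpha<1$ and whose currents have no holomorphic disk in their support.

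The proof in \cite{YY} uses a partial Legendre transform. It needs positivity and continuity of the full real Hessian in order to make $u$ transversally convex. The rough Frobenius theorem of Yao \cite{Yao} requires a log-Lipschitz distribution, whereas $\ker T$ is only known to be continuous. Airapetyan \cite{Ai} characterized the $C^1$ CR manifolds that are foliated by complex manifolds of maximal dimension as the locally polynomially convex ones. The relevant manifold here, the graph of $\partial u$, need not even be Lipschitz when $T$ is continuous. Moreover, the real analogue of the problem has a negative answer. For $H=y^2/2-|x|^{3/2}$, the form $dx\wedge dy+dH\wedge dt$ on $\R^3$ is continuous, closed and of constant rank, but its kernel has two integral curves through the origin, given by $x=0$ and $x=t^4/64$ with $y=\dot x$.

We show that in the complex setting continuity of $T$ suffices, in every dimension, rank and signature. We write $\ddc=i\partial\dbar$ and denote Lebesgue measure by $\lambda$. The balls of radius $s$ about the origin in $\C^r$ and $\C^m$ are $B'_s$ and $B''_s$.

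\begin{theorem}\label{thm:main}
Let $T$ be a real $(1,1)$-form with continuous coefficients on $\Omega\subset\C^n$, closed as a current and of constant rank $r$, where $0<r<n$. Put $m=n-r$. Every point of $\Omega$ has a neighborhood $W$ and affine coordinates $(z,w)\in\C^r\times\C^m$ centered at that point with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item \emph{Foliation and uniqueness.} There is a homeomorphism
\[
 \Phi:B'_s\times B''_s\longrightarrow W,\qquad \Phi(\xi,w)=(h_\xi(w),w),\qquad h_\xi(0)=\xi,
\]
such that each $h_\xi$ is holomorphic and its graph $\Gamma_\xi$ has tangent spaces $\ker T$. Every $C^1$ curve in $W$ tangent to $\ker T$ lies in one of these plaques. If $T=\ddc u$, then on each plaque $u$ is pluriharmonic and the coefficients of $\partial u$ are holomorphic.

\item \emph{Transverse regularity.} Write $\ker T=\{dz=v\,dw\}$. Then, uniformly on $W$,
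\begin{equation}\label{eq:modulus}
 |v(x)-v(x')|=o\Bigl(|x-x'|\log\frac1{|x-x'|}\Bigr)\qquad\text{as }|x-x'|\to0,
\end{equation}
and $\Phi^{\pm1}$ are H\"older continuous with every exponent less than one. If $T$ is semidefinite, then $v$ and $\Phi^{\pm1}$ are Lipschitz.

\item \emph{Gain of one derivative.} If $T=\ddc u$ with $u\in C^{k+1,\alpha}$, where $k\ge1$ and $0\le\alpha\le1$, then $v\in C^{k,\alpha}$ and $\Phi$ is a $C^{k,\alpha}$ diffeomorphism.

\item \emph{Uniform laminarity and transverse measure.} With $g=(T_{z_j\bar z_l})_{j,l\le r}$,
\begin{equation}\label{eq:current}
 T^r|_W=2^r\,r!\int_{B'_s}[\Gamma_\xi]\,\det g(\xi,0)\,d\lambda(\xi).
\end{equation}
These transverse measures have constant sign and are invariant under holonomy.
\end{enumerate}
\end{theorem}

In particular, every real $C^2$ solution of \eqref{eq:ma} has a $C^1$ foliation. For $n=2$ this contains the main theorem of \cite{YY}, with $C^1$ in place of Lipschitz for both the flow boxes and the null slope. (If $T\ge0$, a holomorphic curve on which $u$ is harmonic is tangent to $\ker T$, so (i) includes their uniqueness statement.) The $C^1$ regularity also lets us pass to hypersurfaces, with no pseudoconvexity assumption.

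\begin{corollary}\label{cor:hyper}
Let $M\subset\C^n$ be a real hypersurface of class $C^2$ whose Levi-null spaces have constant complex dimension $m\ge1$. Then $M$ has a $C^1$ foliation by complex $m$-dimensional manifolds tangent to these spaces.
\end{corollary}

Neither \eqref{eq:modulus} nor (iii) can be improved.

\begin{proposition}\label{prop:sharp}
\textup{(a)} Let $\gamma(t)>0$ tend to $0$ as $t\to0$. Near $0\in\C^3$ there is a continuous closed real $(1,1)$-form of rank two whose holonomy is not Lipschitz and for which
\[
 \limsup_{x\to0}\frac{|v(x)-v(0)|}{\gamma(|x|)\,|x|\log(1/|x|)}=\infty .
\]
\textup{(b)} For every real $\varphi\in C^{k,\alpha}(\R)$, $k\ge1$, there is a plurisubharmonic $u\in C^{k+1,\alpha}$ near $0\in\C^2$, of Levi rank one, with $v(z,0)=\varphi(\re z)$ and $h_\xi(w)=\xi+w\varphi(\re\xi)$.
\end{proposition}

Constancy of the rank is needed, as the example $|zw|^2$ in \cite{YY} shows. We do not treat forms with discontinuous coefficients.

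The proof starts from a comparison argument that uses only the number of negative eigenvalues of $T$. It yields an improvement-of-flatness lemma, in the spirit of Savin \cite{Sa}, in which the transverse scale shrinks much faster than the leaf scale. Iteration produces holomorphic graphs that are integral manifolds to arbitrarily high order. Their Taylor coefficients define a formal leaf through each point, and Bernstein's maximum principle technique shows that it converges.

For (ii), an energy estimate first gives $v$ one transverse derivative in $L^2$. This justifies, on almost every leaf, structure equations of the kind studied for smooth foliations by Bedford and Burns \cite{BB,Bu}. We then pass from $L^p$ bounds to a logarithmic modulus, as in Yudovich's work \cite{Yu}. Part (iii) uses a linear form of the Hardy-space estimate of \cite{YY}.

\section{Preliminaries}\label{sec:prelim}

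Put $U_t=B'_t\times B''_t$, and let $\Delta_t\subset\C$ be the disk of radius $t$. Constants $C$ depend only on $n$. We identify $T=i\sum T_{a\bar b}\,dx_a\wedge d\bar x_b$ with the Hermitian form $T[X]=\sum T_{a\bar b}X_a\bar X_b$.

On a convex domain, a continuous closed real $(1,1)$-form $T$ has a real potential $u$. Since $\Delta u$ is continuous, $u\in W^{2,p}_{\mathrm{loc}}$ for all finite $p$, and so $u\in C^1$. Mollification shows that, for every holomorphic map $f$,
\begin{equation}\label{eq:chain}
 \ddc(u\circ f)=f^*T,\qquad \dbar(u_{x_a}\circ f)=\sum_bT_{a\bar b}(f)\,d\bar f_b .
\end{equation}

Suppose that $T$ has rank $r$. Coordinates $x=(z,w)$ are \emph{adapted} if the block $g=(T_{z_j\bar z_l})$ is invertible. There is then a continuous $r\times m$ matrix $v$ such that
\begin{equation}\label{eq:factor}
 T[(\dot z,\dot w)]=g[\dot z-v\dot w].
\end{equation}
Our model is $u_0=\sum_{j\le r}\sigma_j|z_j|^2$, with $\sigma_j=\pm1$. We put $T_0=\ddc u_0$ and $g_0=\operatorname{diag}(\sigma_j)$. An affine change of coordinates moves any given point to the origin and makes $T(0)=T_0$. Replacing the coefficients $T_{a\bar b}(x)$ by $T_{a\bar b}(\rho x)$, with $\rho$ small, then makes $T$ as close to $T_0$ as we wish on any fixed bounded set. We call this \emph{normalizing} $T$.

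If $T-T_0$ is uniformly small on $U_2$, then $T$ has a potential $u$ with $u-u_0$ uniformly small on $U_1$. Indeed, $\ddc$ maps the Fr\'echet space of continuous real functions on $U_2$ with continuous Levi form onto the space of continuous closed real $(1,1)$-forms, and the open mapping theorem applies.

\section{Approximate leaves of arbitrary order}

\subsection{Improvement of flatness}

For small $\eta>0$, let $\cA(\eta)$ be the class of real functions $u$ on $U_1$ such that $\ddc u$ is continuous of rank $r$ and
\[
 |u-u_0|\le\eta,\qquad |g-g_0|\le\eta^2.
\]
No bound on $v$ is imposed.

\begin{lemma}\label{lem:linear}
For $u\in\cA(\eta)$ we have $u=u_0+\eta H+o(\eta)$ on $U_{1/2}$, where $H$ is continuous, $|H|\le1$, and $H$ is pluriharmonic in $z$ and in $w$ separately. The error is uniform in $u$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Put $\psi=u-u_0$. Since $|\psi|\le\eta$ and $|\Delta_z\psi|\le C\eta^2$, we have $|\nabla_z\psi|\le C\eta$ for $|z|\le3/4$. Fix $|z_0|\le1/2$ and a closed disk $D\subset B''_1$ in a complex line. Let $b$ be the harmonic function on $D$ with boundary values $\psi(z_0,\cdot)$. We claim that
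\begin{equation}\label{eq:poisson}
 |\psi(z_0,\cdot)-b|\le C\eta^2\quad\text{on }D.
\end{equation}
For $t>0$ consider, on $\overline{B'_{3/4}}\times D$, the function
\[
 \Psi=\psi-b(w)-\tfrac12|z-z_0|^2+t|w|^2 .
\]
Let $\nu$ be the number of negative $\sigma_j$. By \eqref{eq:factor}, the restriction of $\ddc u$ to this $(r+1)$-dimensional slice has exactly $\nu$ negative eigenvalues. The restriction of $T_0+\ddc(\frac12|z|^2-t|w|^2)$ has $\nu+1$. Their difference $\ddc\Psi$ therefore has a positive eigenvalue at every point. This persists when $\psi$ is mollified, so $\Psi$ attains its maximum on the boundary.

Where $|z|=3/4$, we have $\Psi\le2\eta-\frac1{32}+t\le t$. Over $\partial D$,
\[
 \Psi\le C\eta|z-z_0|-\tfrac12|z-z_0|^2+t\le C\eta^2+t .
\]
Taking $z=z_0$ and letting $t\to0$ proves one half of \eqref{eq:poisson}. The other half follows on replacing $u,u_0$ by $-u,-u_0$.

Applying \eqref{eq:poisson} to disks of radius $1/4$ gives $|\psi(x)-\psi(x')|\le C\eta|x-x'|+C\eta^2$ on $U_{1/2}$. Hence, if $u_j\in\cA(\eta_j)$ and $\eta_j\to0$, a subsequence of $(u_j-u_0)/\eta_j$ converges uniformly on $U_{1/2}$. The limit is pluriharmonic in $w$ by \eqref{eq:poisson}, and in $z$ by the bound on $g-g_0$. This proves the lemma.
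\end{proof}

The important point in the next lemma is that $\theta$ does not depend on $N$.

\begin{lemma}\label{lem:step}
There is $\theta=\theta(n)\in(0,1/8)$ with the following property. For each integer $N\ge2$ there is $\eta_N>0$ such that, if $u\in\cA(\eta)$ and $\eta\le\eta_N$, then
\[
 \theta^{-2N}u\bigl(f(\theta w)+\theta^Nz,\ \theta w\bigr)
\]
belongs to $\cA(\eta)$ modulo a pluriharmonic function, for some holomorphic $f:B''_{1/4}\to\C^r$ with $f(0)=0$ and $|f|\le C\eta$.
\end{lemma}

\begin{proof}
The function $H$ of Lemma~\ref{lem:linear} is harmonic, so its derivatives satisfy universal interior bounds. On $U_{1/4}$,
\[
 H=H(0,w)+2\re\sum a_j(w)z_j+\re\sum a_{jl}z_jz_l+O(|w||z|^2+|z|^3),
\]
with constants $a_{jl}$ and complex-valued pluriharmonic functions $a_j$. Write $a_j=b_j-\sigma_j\bar\varphi_j$, where $b_j,\varphi_j$ are holomorphic and $\varphi_j(0)=0$. Then $|\varphi|\le C$ on $B''_{1/4}$. For $f=\eta\varphi$,
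\[
 u_0(f+z)=u_0(z)+2\eta\re\sum\sigma_j\bar\varphi_jz_j+O(\eta^2),
 \qquad \eta H(f+z,w)=\eta H(z,w)+O(\eta^2).
\]
The terms containing $\bar\varphi_j$ cancel in the sum. Thus, for $|z|<\theta^N$ and $|w|<\theta$, the function $u(f(w)+z,w)-u_0(z)$ is pluriharmonic up to an error at most $C\eta\theta^{2N+1}+o(\eta)$. Choose $\theta$ with $C\theta\le1/2$, and then $\eta_N$ so that the last term is at most $\eta\theta^{2N}/2$. The change of variables preserves the rank and the values of $g$.
\end{proof}

Iterating the lemma gives maps $f_0,f_1,\dots$ such that, modulo pluriharmonic functions,
\begin{equation}\label{eq:iterate}
 u^{(k)}=\theta^{-2kN}u\bigl(F_k(\theta^kw)+\theta^{kN}z,\theta^kw\bigr)\in\cA(\eta),
 \qquad F_k(w)=\sum_{j<k}\theta^{jN}f_j(\theta^{-j}w).
\end{equation}

\subsection{The null slope in thin tubes}

\begin{lemma}\label{lem:slope}
If $u\in\cA(\eta)$ and $4\eta\le\eta_2$, then $|v|\le C\eta$ on $U_{1/2}$.
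\end{lemma}

\begin{proof}
For $x_0\in U_{1/2}$, the function $4u(x_0+x/2)$ lies in $\cA(4\eta)$ modulo an affine function. So it suffices to estimate $v(0)$ when $\eta\le\eta_2$. Use \eqref{eq:iterate} with $N=2$. Cauchy's estimates show that $dF_k(0)$ tends to a limit $A$ with $|A|\le C\eta$, and that $|D^2F_k|\le Ck$ on $B''_{\theta^k}$.

Fix $R>0$. For large $k$, the functions $u^{(k)}(z,R\theta^kw)$ are defined on $U_1$ and bounded by $2$. Since $\ddc u$ is continuous, their Levi forms converge uniformly to the constant form
\[
 g(0)\bigl[\dot z+R(A-v(0))\dot w\bigr].
\]
Integration by parts against a fixed test function bounds the coefficients of this form by $C$. Hence $R|A-v(0)|\le C$ for every $R$, and $v(0)=A$.
\end{proof}

\begin{proposition}\label{prop:tubes}
Let $T$ be continuous, closed and of rank $r$ on a domain with adapted coordinates. Let $K$ be a compact subset and let $N\ge2$. There are sequences $\ell_k=\theta^k\ell_0>0$ and $\delta_k=\theta^{kN}\delta_0>0$ with the following property. For each $x=(z_x,w_x)\in K$ and $k\ge0$, there is a holomorphic map $F_{x,k}$ on $\{|w-w_x|<\ell_k\}$ with $F_{x,k}(w_x)=z_x$ and
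\begin{equation}\label{eq:tube}
 |v(z,w)-dF_{x,k}(w)|\le\frac{\delta_k}{4\ell_k}
 \qquad\text{whenever }|z-F_{x,k}(w)|<\delta_k .
\end{equation}
\end{proposition}

\begin{proof}
Normalize at $x$ by the substitution
\[
 (z,w)=\bigl(z_x+\rho Lz'+\rho v(x)w',\ w_x+\rho w'\bigr),
\]
where $L$ transforms $g(x)$ into $g_0$ and $|L^{\pm1}|\le C_K$. Given $\eta\le\min(\eta_N,\eta_2/4)$, uniform continuity gives a $\rho$, independent of $x$, for which the normalized form has a potential in $\cA(\eta)$. Let $v'$ be its null slope. The null slope of $u^{(k)}$ in \eqref{eq:iterate} is $\theta^{k-kN}(v'-dF_k)$, so Lemma~\ref{lem:slope} gives
\[
 |v'-dF_k|\le C\eta\,\theta^{k(N-1)}\quad\text{for }|w'|<\theta^k/2,\quad |z'-F_k(w')|<\theta^{kN}/2 .
\]
Return to the original coordinates, and take $\ell_0=\rho/2$, $\delta_0=\rho/(2C_K)$ and $4CC_K^2\eta\le1$.
\end{proof}

Taking $N=2$ and $w=w_x$, we see in particular that $v$ is locally $\frac12$-H\"older in $z$, uniformly in $w$.

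\section{Construction of the foliation}\label{sec:foliation}

Normalize $T$ so that the coordinates are adapted and $|v|\le1$ on $\{|x|<3\}$. Let $e_1,\dots,e_m$ denote the standard basis of $\C^m$, and also the corresponding multi-indices.

\subsection{Formal leaves}

A \emph{lift} from $x$ is a $C^1$ curve $(z(t),w_x+te)$, $0\le t\le1$, with $z(0)=z_x$ and $\dot z=ve$. Lifts exist for all small $e\in\C^m$ by Peano's theorem. We write $x\rightsquigarrow x'$ if $x'=(z',w')$ is the endpoint of a lift from $x$.

\begin{lemma}\label{lem:jets}
There are continuous maps $c_\beta:\{|x|<2\}\to\C^r$, $\beta\in\mathbb N^m$, with $c_0=z$ and $c_{e_\mu}=ve_\mu$, such that
\begin{equation}\label{eq:taylor}
 c_\beta(x')=\sum_{|\gamma|\le2}c_{\beta+\gamma}(x)\frac{(w'-w_x)^\gamma}{\gamma!}+o(|w'-w_x|^2)
\end{equation}
as $x'\to x$ with $x\rightsquigarrow x'$.
\end{lemma}

\begin{proof}
Fix $N$ and apply Proposition~\ref{prop:tubes} with $K=\{|x|\le2\}$. Implied constants may depend on $N$ and $T$. Let $w(t)$, $0\le t\le1$, be a segment of length at most $\ell_k$ in the domain of $F_{x,k}$, and let $y(t)$ satisfy $|\dot y-v(y,w)\dot w|\le\delta_k/4$. As long as $|y-F_{x,k}(w)|<\delta_k$, this difference has speed at most $\delta_k/2$, by \eqref{eq:tube}. For a lift the speed is at most $\delta_k/4$. Applying this to lifts, to $F_{x,k+1}$ and to $F_{x',k}$ gives three facts.
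\begin{enumerate}[label=(\alph*)]
\item If $x\rightsquigarrow x'$ and $|w'-w_x|<\ell_k$, then $|z'-F_{x,k}(w')|\le\delta_k/4$.
\item $|F_{x,k+1}-F_{x,k}|<\delta_k$ on $\{|w-w_x|<\ell_{k+1}\}$.
\item If $x'\in K$, $|w'-w_x|\le\ell_k/2$ and $|z'-F_{x,k}(w')|\le\delta_k/4$, then $|F_{x',k}-F_{x,k}|<\delta_k$ on $\{|w-w'|<\ell_k/2\}$.
\end{enumerate}
Let $|\beta|<N$. By (b) and Cauchy's estimates, $\partial^\beta F_{x,k}(w_x)$ converges to a limit $c_\beta(x)$, with error $O(\ell_k^{N-|\beta|})$. Clearly $c_0=z$, and \eqref{eq:tube} gives $c_{e_\mu}=ve_\mu$. For $x'$ as in (c),
\begin{equation}\label{eq:nearby}
 c_\beta(x')=\partial^\beta F_{x,k}(w')+O(\ell_k^{N-|\beta|}).
\end{equation}
For fixed $k$ this applies to all $x'$ close to $x$, so $c_\beta$ is continuous.

Now let $x\rightsquigarrow x'$, and choose $k$ with $\ell_{k+1}<2|w'-w_x|\le\ell_k$. By (a), formula \eqref{eq:nearby} holds. Summing the Cauchy estimates from (b) shows that the derivatives of $F_{x,k}$ of order $N$ are $O(k+1)$ on $\{|w-w_x|\le\ell_k/2\}$. Taylor's formula gives
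\[
 c_\beta(x')=\sum_{|\gamma|<N-|\beta|}c_{\beta+\gamma}(x)\frac{(w'-w_x)^\gamma}{\gamma!}+O\bigl((k+1)\ell_k^{N-|\beta|}\bigr),
\]
and the error is $o(|w'-w_x|^{N-1-|\beta|})$. The case $\beta=0$ determines the $c_\gamma(x)$ in terms of the lifts. So they do not depend on $N$ or on the choice of the $F_{x,k}$. Taking $N\ge|\beta|+3$ proves \eqref{eq:taylor}.
\end{proof}

\subsection{Cauchy estimates and convergence}

\begin{lemma}\label{lem:cauchy}
On $\{|x|\le1/2\}$ we have $|c_\beta|\le C^{|\beta|}\,|\beta|!$.
\end{lemma}

\begin{proof}
We show that, for $0<\tau<\rho\le1$,
\begin{equation}\label{eq:bernstein}
 \max_{|x|\le\rho-\tau}|c_{\beta+e_\mu}|\le\frac C\tau\max_{|x|\le\rho}|c_\beta| .
\end{equation}
Applying this $|\beta|$ times with $\tau=1/(2|\beta|)$ proves the lemma.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{|x|\le\rho-\tau\}$ and supported in $\{|x|<\rho\}$, with $|D^j\chi|\le C\tau^{-j}$ for $j=1,2$. For $t>0$ and a constant $A$, put
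\[
 \Psi=\chi^2|c_{\beta+e_\mu}|^2+A\tau^{-2}|c_\beta|^2+t|w|^2.
\]
Suppose that $\Psi$ attains its maximum over $\{|x|\le\rho\}$ at an interior point $x$. For small $\zeta\in\C$, choose $x'$ over $w_x+\zeta e_\mu$ with $x\rightsquigarrow x'$. By \eqref{eq:taylor}, the quantities $x'$, $c_\beta(x')$ and $c_{\beta+e_\mu}(x')$ agree up to $o(|\zeta|^2)$ with holomorphic polynomials $X(\zeta)$, $a(\zeta)$ and $b(\zeta)$. Here $|X'(0)|\le2$ and $a'(0)=b(0)$.

Substituting these polynomials in $\Psi$ gives a smooth function $\widetilde\Psi$ with $\widetilde\Psi(\zeta)\le\widetilde\Psi(0)+o(|\zeta|^2)$. Thus $\widetilde\Psi_{\zeta\bar\zeta}(0)\le0$. On the other hand, at $\zeta=0$,
\[
 \widetilde\Psi_{\zeta\bar\zeta}\ge\chi^2|b'|^2-C\tau^{-1}\chi|b||b'|+(A-C)\tau^{-2}|b|^2+t,
\]
which is positive if $A=A(n)$ is large. So the maximum is attained on the boundary, where $\chi=0$. Letting $t\to0$ gives \eqref{eq:bernstein}.
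\end{proof}

\begin{proposition}\label{prop:leaves}
There is $s_0>0$ such that the series
\[
 H_x(w)=\sum_\beta c_\beta(x)\frac{(w-w_x)^\beta}{\beta!}
\]
converges uniformly for $|x|<1/4$ and $|w-w_x|<s_0$. Its graph is tangent to $\ker T$ and contains every lift from $x$ with $|e|<s_0$. In particular, such lifts are unique.
\end{proposition}

\begin{proof}
Convergence follows from Lemma~\ref{lem:cauchy}. If $s_0$ is small, lifts $x(t)$ with $|e|<s_0$ exist and stay in $\{|x|<1/2\}$. By \eqref{eq:taylor}, applied forwards and backwards along the lift, each $c_\beta(x(t))$ is smooth and
\[
 \frac1{j!}\frac{d^j}{dt^j}c_\beta(x(t))=\sum_{|\gamma|=j}c_{\beta+\gamma}(x(t))\frac{e^\gamma}{\gamma!}.
\]
For $|\beta|\le1$ and $s_0$ small, Lemma~\ref{lem:cauchy} shows that the right side tends to zero uniformly as $j\to\infty$. Taylor's formula then gives $c_\beta(x(1))=\partial^\beta H_x(w_x+e)$. For $\beta=0$ this says that $x(1)$ lies on the graph. For $|\beta|=1$ it says that $dH_x=v$ at that point.
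\end{proof}

Put $h_\xi=H_{(\xi,0)}$ and take $s$ small. The map $\Phi$ is continuous because the $c_\beta$ are. It is injective by uniqueness of the lifts of the segment from $w$ back to $0$. By invariance of domain, it is a homeomorphism onto an open set $W$.

A germ of a complex $m$-manifold tangent to $\ker T$ is a graph over $w$, hence a union of lifts. It therefore coincides with a plaque, and different flow boxes are compatible. The assertions about $u$ follow from \eqref{eq:chain}. This proves Theorem~\ref{thm:main}(i), except for the statement on arbitrary tangent curves, which is proved in Section~\ref{sec:modulus}.

\section{Transverse measures and laminarity}

Let $a=2^rr!\det g$, so that $T^r$ restricts to $a\,d\lambda(z)$ on each slice $w=\mathrm{const}$.

\begin{lemma}\label{lem:measure}
For each $w\in B''_s$, the map $\xi\mapsto h_\xi(w)$ sends the measure $a(\xi,0)\,d\lambda(\xi)$ to the restriction of $a(z,w)\,d\lambda(z)$ to its image.
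\end{lemma}

\begin{proof}
Pull back a mollification of $T$ by the map $(z,t)\mapsto(z,tw)$, $t\in\R$. The result is a smooth closed two-form in $2r+1$ real variables that is nondegenerate on the slices $t=\mathrm{const}$. Its kernel is spanned by a smooth field $\partial_t+Y$, with $Y$ tangent to these slices. By Cartan's formula the flow of this field preserves the form. Hence its time-one map has the stated property for the mollified form.

As the mollification parameter tends to zero, $Y\to v(z,tw)w$ uniformly. By the Arzel\`a--Ascoli theorem and uniqueness of lifts, the time-one maps and their inverses converge locally uniformly to $\xi\mapsto h_\xi(w)$ and its inverse. The identity of measures passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iv)}]
Let $\psi$ be a test form of degree $2m$ on $W$. Substituting $dz=v\,dw$ turns it into $\psi_0(z,w)\,d\lambda(w)$. By \eqref{eq:factor}, $T^r\wedge\psi=a\psi_0\,d\lambda(z)\,d\lambda(w)$. Lemma~\ref{lem:measure} and Fubini's theorem give
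\[
 \int_WT^r\wedge\psi=\int_{B'_s}a(\xi,0)\int_{B''_s}\psi_0(h_\xi(w),w)\,d\lambda(w)\,d\lambda(\xi).
\]
The inner integral is $\int_{\Gamma_\xi}\psi$, which proves \eqref{eq:current}. Testing against continuous forms $\varphi(\xi)\chi(w)\,d\lambda(w)$ shows that the current determines the transverse measure in every smaller flow box. Hence the measures agree on overlaps.
\end{proof}

\section{Transverse regularity}

Let $\eps>0$ be a small constant depending only on $n$. Normalize $T$ so that $|g-g_0|\le\eps$ and $|v|\le1/10$ on a flow box $W$, and then dilate so that $W\supset U_4$. Write $T=\ddc u$ on $U_4$.

We estimate the real differential $d_zv$ one column at a time. To this end, fix all but one of the coordinates $w_\mu$ near $0$, and label the plaques by their positions over the origin of the remaining coordinate. In Sections~\ref{sec:energy} and~\ref{sec:leafwise} we may thus assume that $m=1$, and work on $B'_4\times\Delta_3$. The constants will not depend on the slice. By Lemma~\ref{lem:measure}, Lebesgue measure in $(z,w)$ is comparable to Lebesgue measure in $(\xi,w)$. The symbols $\partial$ and $\dbar$ without subscripts now denote the derivatives in $w$ and $\bar w$ \emph{along the plaques}.

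\subsection{An energy estimate}\label{sec:energy}

Let $\kappa\ge0$ be a radial mollifier supported in $B'_1$. A subscript $\delta\le1$ on $u$, $g$, $v$ or $f$ denotes convolution in $z$ with the rescaled kernel $\kappa_\delta$. Let $D,D'$ be any of the operators $\partial_{z_j},\partial_{\bar z_j}$. Apply \eqref{eq:chain} to $Du_\delta$ and $DD'u_\delta$ along a plaque. By \eqref{eq:factor}, with the variable $w$ suppressed,
\begin{align}
 \partial(D\partial_{\bar z_k}u_\delta)&=-\int(D\kappa_\delta)(z-z')\sum_lg_{l\bar k}(z')\bigl(v^l(z')-v^l(z)\bigr)\,d\lambda(z'),\label{eq:first}\\
 \partial\dbar(DD'u_\delta)&=\int(DD'\kappa_\delta)(z-z')\;g(z')\bigl[v(z')-v(z)\bigr]\,d\lambda(z').\label{eq:second}
\end{align}

\begin{lemma}\label{lem:energy}
The distributional derivative $d_zv$ belongs to $L^2(U_2)$.
\end{lemma}

\begin{proof}
For a function $f$, put
\[
 L_\delta f(z,w)=\Bigl(\delta^{-2}\int_{B'_1}|f(z+\delta y,w)-f(z,w)|^2\,d\lambda(y)\Bigr)^{1/2}.
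\]
Formulas \eqref{eq:first} and \eqref{eq:second} give
\[
 \bigl|\partial(g_{j\bar k})_\delta+\sigma_k\partial_{z_j}v^k_\delta\bigr|\le C\eps L_\delta v,
 \qquad |\partial\dbar g_\delta|\le C(L_\delta v)^2 .
\]
Take a cutoff $\chi\in C_c^\infty(U_3)$ equal to $1$ on $U_2$. Since $|g_\delta-g_0|\le\eps$, integration by parts on a plaque yields
\[
 \int\chi^2|\partial g_\delta|^2\le C\eps\int\chi^2|\partial\dbar g_\delta|+C\eps\int\chi|\partial g_\delta| .
\]
Absorb the last term and integrate over the plaques that meet $U_3$. We obtain
\[
 \|\chi\partial_zv_\delta\|_2^2\le C+C\eps\|\chi L_\delta v\|_2^2 .
\]
Put $f=\chi v$, extended by zero. As $v$ is bounded, commuting $\chi$ with these operators produces bounded errors with bounded support. Hence
\begin{equation}\label{eq:energy}
 \|\partial_zf_\delta\|_2^2\le C+C\eps\|L_\delta f\|_2^2 .
\end{equation}

Let $\hat f(\zeta,w)$ be the Fourier transform in $z$, and set
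\[
 E(R)=\iint_{|\zeta|\le R}|\zeta|^2|\hat f|^2\,d\lambda(\zeta)\,d\lambda(w),\qquad R\ge1.
\]
Since $\hat\kappa\ge\cos1$ on the unit ball, Plancherel's theorem gives $E(R)\le C\|\partial_zf_{1/R}\|_2^2$. It also gives
\[
 \|L_{1/R}f\|_2^2\le C\iint\min(|\zeta|^2,R^2)|\hat f|^2\le C\sum_{j\ge0}4^{-j}E(2^jR).
\]
Thus \eqref{eq:energy} implies, with $C_0=C_0(n)$,
\[
 E(R)\le C_0+C_0\eps\sum_{j\ge0}4^{-j}E(2^jR).
\]
Take $C_0\eps\le1/4$. Then any bound $E(R)\le b_0+b_1R$ with $b_0,b_1\ge0$ improves to $E(R)\le C_0+(b_0+b_1R)/2$. Some such bound holds, because $f$ is $\frac12$-H\"older in $z$. Iteration gives $E\le2C_0$.
\end{proof}

\subsection{Structure equations on almost every plaque}\label{sec:leafwise}

Consider the matrices, with $j$ the row index,
\[
 P=(\partial_{z_j}v^l),\qquad Q=(\partial_{\bar z_j}v^l),\qquad S=(u_{\bar z_j\bar z_l}).
\]

\begin{lemma}\label{lem:structure}
For almost every $\xi\in B'_1$, the following hold in the sense of distributions on the plaque $\Gamma_\xi$ over $\Delta_{3/2}$. The matrix $q=\bar g^{-1}Q$ is holomorphic, and
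\begin{equation}\label{eq:structure}
 \partial S=-\bar g\,q\,g,\qquad \partial g=-Pg,\qquad \dbar P=-(QgQ^*)^{t}g^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:energy}, the quotient $(v(z+\delta y,w)-v(z,w))/\delta$ converges to $d_zv(z,w)y$ in $L^2(U_{3/2}\times B'_1)$. As $g$ is continuous, the right sides of \eqref{eq:first} and \eqref{eq:second} converge in $L^1(U_{3/2})$ to
\[
 -\sum_lg_{l\bar k}Dv^l\qquad\text{and}\qquad
 \sum_{j,l}g_{j\bar l}\bigl(Dv^j\,D'\bar v^l+D'v^j\,D\bar v^l\bigr).
\]
Also $DD'u_\delta\to DD'u$ in $L^1(U_{3/2})$. Along a subsequence, these convergences hold in $L^1$ on almost every plaque, and $P,Q$ are square integrable there. With $Y=Qg$ we obtain
\begin{align*}
 \partial g&=-Pg,& \partial\dbar g&=PgP^*+(QgQ^*)^t,\\
 \partial S&=-Y,& \partial\dbar S&=YP^*+(YP^*)^t .
\end{align*}
Since $S$ is symmetric, so is $Y$, and therefore $\dbar Y=-YP^*-\bar PY$. Since $g$ is Hermitian, $\dbar g=-gP^*$. Thus $g^{-1}$ is continuous and of class $W^{1,2}$ on the plaque, with
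\[
 \dbar(g^{-1})=P^*g^{-1},\qquad \dbar(\bar g^{-1})=\bar g^{-1}\bar P .
\]
The product rule for $\dbar$ holds when one factor is continuous and $W^{1,2}$, and the other is in $L^2$ with $\dbar$-derivative in $L^1$; to see this, mollify the first factor. Applied to $q=\bar g^{-1}Yg^{-1}$, it gives $\dbar q=0$. Applied to $P=-(\partial g)g^{-1}$, it gives the last identity in \eqref{eq:structure}.
\end{proof}

\begin{lemma}\label{lem:leafbound}
On each of these plaques, $|P|+|Q|\le CM(\xi)$ over $\Delta_{1/4}$, where
\[
 M(\xi)=1+\int_{\Delta_1}|S(h_\xi(w),w)|\,d\lambda(w).
\]
If $T$ is semidefinite, the same bound holds with $M=1$.
\end{lemma}

\begin{proof}
Average the first identity in \eqref{eq:structure} against a radial mollifier on a disk $D(w,t)\subset\Delta_1$. The mean value property of $q$ gives
\[
 |q(w)|\le CMt^{-3}+C\eps\sup_{D(w,t)}|q| .
\]
Take $t=d/2$, where $d=1-|w|$. Then $\sup d^3|q|\le CM+C\eps\sup d^3|q|$, and the supremum over $\Delta_1$ is finite. So $|Q|\le CM$ on $\Delta_{1/2}$.

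If $g_0=\pm I$, then \eqref{eq:structure} gives
\[
 \partial\dbar\log|\det g|=\tr\bigl((QgQ^*)^tg^{-1}\bigr)\ge\tfrac12|Q|^2 .
\]
Integrating against a cutoff bounds $q$ in $L^2(\Delta_1)$. In this case, therefore, $|Q|\le C$ on $\Delta_{1/2}$.

Since $\dbar P$ is locally bounded, $P$ is continuous on $\Delta_{3/2}$. On $\Delta_{1/2}$ we have $|\dbar P|\le CM^2$. By the Cauchy--Pompeiu formula, $P(w)$ differs from its radial average on $D(w,t)\subset\Delta_{1/2}$ by at most $CtM^2$. Averaging $\partial g=-Pg$ now gives
\[
 |P(w)|\le CtM^2+Ct^{-1}+C\eps\sup_{D(w,t)}|P| .
\]
Take $t=d/(2M)$, where this time $d=\frac12-|w|$. Absorbing the last term as before, we get $\sup d|P|\le CM$.
\end{proof}

\subsection{The modulus of continuity}\label{sec:modulus}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)} and completion of \textup{(i)}]
Let $\phi=\chi(z)u(z,w)$, where $\chi\in C_c^\infty(B'_3)$ equals $1$ on $B'_2$. The Calder\'on--Zygmund inequality in $L^p(\C^r)$ has constant at most $Cp$ for $p\ge2$. Applied to $\phi-\phi_\delta$, it gives
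\[
 \|S(\cdot,w)\|_{L^p(B'_2)}\le C(\delta,u)+Cp\,\|\Delta_z\phi-(\Delta_z\phi)_\delta\|_\infty .
\]
The function $\Delta_z\phi$ is uniformly continuous for $|w|\le2$. So the left side is $o(p)$ as $p\to\infty$, uniformly in $w$ and in the frozen coordinates.

Lemma~\ref{lem:leafbound}, Minkowski's inequality and Lemma~\ref{lem:measure} now give
\[
 \|d_zv(\cdot,w)\|_{L^p(B'_{1/2})}\le C\|M\|_{L^p(B'_1)}=o(p),
\]
uniformly for almost every small $w$. This holds for each column of $v$, so we return to arbitrary $m$. Morrey's inequality, whose constant is uniform for $p\ge4r$, yields
\[
 |v(z,w)-v(z',w)|\le o(p)\,|z-z'|^{1-2r/p}\qquad(z,z'\in B'_{1/4}).
\]
By continuity this holds for all small $w$. Choosing $p=\log(1/|z-z'|)$ proves \eqref{eq:modulus} on the slices $w=\mathrm{const}$. Along the plaques, $v=dh_\xi$ is bounded and holomorphic, hence uniformly Lipschitz near the origin. So \eqref{eq:modulus} holds after shrinking $W$. In the semidefinite case $d_zv$ is bounded, and $v$ is Lipschitz.

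For $\xi\ne\xi'$ put $d(t)=|h_\xi(tw)-h_{\xi'}(tw)|$. By \eqref{eq:modulus}, for each $\tau>0$ there is $C_\tau$ such that
\[
 |(\log d)'|\le C_\tau+\tau|\log d| .
\]
By Gronwall's inequality, $\xi\mapsto h_\xi(w)$ and its inverse are H\"older with exponent $e^{-\tau}$, uniformly in $w$. As $dh_\xi$ is bounded, the same is true of $\Phi^{\pm1}$. If $v$ is Lipschitz we may take $\tau=0$.

Finally, let $(z(t),w(t))$ be a $C^1$ curve in $W$ tangent to $\ker T$ and starting on $\Gamma_\xi$. Both $z(t)$ and $h_\xi(w(t))$ solve $\dot z=v(z,w)\dot w$. They agree by \eqref{eq:modulus} and Osgood's uniqueness theorem.
\end{proof}

\subsection{Potentials of class $C^2$ and higher}

\begin{lemma}\label{lem:hardy}
Let $J:B''_s\to\C^r$ be holomorphic. Suppose that
\begin{equation}\label{eq:RH}
 g_0\bar J+AJ+F\quad\text{is holomorphic on }B''_s,
\end{equation}
where $F$ is continuous and $A(w)$ is a continuous family of real-linear maps of norm at most $1/2$. Then $\|J\|\le2|J(0)|+2\|F\|$ in the normalized $L^2$ norm of every sphere $|w|=t<s$.
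\end{lemma}

\begin{proof}
On the sphere, $g_0\overline{(J-J(0))}$ is orthogonal to all holomorphic maps, including constants. Pairing it with \eqref{eq:RH} gives $\|J-J(0)\|\le\frac12\|J\|+\|F\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Put $E=(u_{z_j}-\sigma_j\bar z_j)_{j\le r}$, a map of class $C^{k,\alpha}$. After subtracting a pluriharmonic quadratic polynomial from $u$, we have $d_zE(0)=0$. Shrink $W$ so that $|d_zE|\le1/2$ on a convex neighborhood of it. By (i), the map $g_0\bar h_\xi+E(h_\xi,w)$ is holomorphic in $w$.

For $y\in\C^r$ and real $t\ne0$, the quotient $J=(h_{\xi+ty}-h_\xi)/t$ satisfies \eqref{eq:RH} with $F=0$ and $J(0)=y$, where $A$ is an average of $d_zE$. By Lemma~\ref{lem:hardy} these quotients form a normal family. Every limit as $t\to0$ solves the same problem with $A=d_zE(h_\xi,w)$, and the lemma shows that this solution is unique. So the directional derivatives of $h$ in $\xi$ exist. The same compactness and uniqueness show that they are continuous.

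Suppose that $h$ has continuous $\xi$-derivatives up to order $j$, where $1\le j\le k$. Each derivative $J$ of order $j$ satisfies \eqref{eq:RH} with $A=d_zE(h_\xi,w)$, and $J(0)$ is independent of $\xi$. Here $F$ is a polynomial in the $\xi$-derivatives of $h$ of order less than $j$ and the derivatives of $E$ of order at most $j$ at $(h_\xi,w)$. The difference $J_{\xi'}-J_\xi$ vanishes at $w=0$ and satisfies \eqref{eq:RH} with coefficient $A_{\xi'}$ and free term
\[
 (A_{\xi'}-A_\xi)J_\xi+F_{\xi'}-F_\xi .
\]
If $j<k$, then $A$ and $F$ are $C^1$ in $\xi$, and the argument with difference quotients shows that $J$ is $C^1$ in $\xi$. If $j=k$, the free term is locally $O(|\xi'-\xi|^\alpha)$, and hence so is $J_{\xi'}-J_\xi$.

Thus $h$ is $C^{k,\alpha}$ in $\xi$, locally uniformly in $w$. By Cauchy's formula, $h$ and $d_wh$ are jointly $C^{k,\alpha}$. Since $d_\xi h=I$ at $w=0$, the map $\Phi$ is a $C^{k,\alpha}$ diffeomorphism for small $s$, and $v=(d_wh)\circ\Phi^{-1}$ is $C^{k,\alpha}$.
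\end{proof}

\section{Hypersurfaces and examples}

\subsection{The Levi foliation of a $C^2$ hypersurface}

\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
Work near $0\in M$, with a $C^2$ defining function $\varrho$ such that $\partial\varrho(0)=dx_n$. We identify $(1,0)$-forms with their coefficient vectors and use the classical description of the Levi-null space through the conormal bundle
\[
 \Lambda=\{(x,p):x\in M,\ p=t\,\partial\varrho(x),\ t>0\}\subset\C^{2n}.
\]
This is a $C^1$ manifold of real dimension $2n$ on which $\re\sum p_a\,dx_a=0$. Its tangent vectors are the pairs $(X,\dot p)$ with $X\in T_xM$ and
\[
 \dot p_a=\tau\varrho_a+t\sum_b(\varrho_{ab}X_b+\varrho_{a\bar b}\bar X_b),\qquad\tau\in\R .
\]
Such a vector remains tangent after multiplication by $i$ exactly when $iX\in T_xM$ and $2it\sum_b\varrho_{a\bar b}\bar X_b=(\tau'-i\tau)\varrho_a$ for some real $\tau'$. Hence the projection to $M$ maps the complex tangent spaces of $\Lambda$ isomorphically onto the Levi-null spaces.

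For small $c>0$, the map $y=x+cp$ is a local diffeomorphism from $\Lambda$ to $\C^n$ at $(0,dx_n)$. Indeed, in the variables $(X,c\tau)$ its differential is a fixed isomorphism plus $O(c)$. In the complex linear coordinates $(y,p)$, the manifold $\Lambda$ is thus locally a $C^1$ graph $p=p(y)$. The function $u=c\re\sum p_a(y)^2$ satisfies $du=2\re\sum p_a\,dy_a$. So $u\in C^2$ and $p=\partial u$.

The complex tangent spaces of the graph of $\partial u$ project isomorphically onto $\ker\ddc u$. Therefore $\ddc u$ has constant rank $n-m$. By Theorem~\ref{thm:main}(i) and (iii), $\Lambda$ has a $C^1$ foliation by complex $m$-manifolds. Each leaf projects to a complex submanifold of $M$ tangent to the Levi-null spaces.

Choose a $C^1$ submanifold $\Sigma\subset M$ through $0$, complementary to the Levi-null space. For $x\in\Sigma$, project the leaf through $(x,\partial\varrho(x))$ to $M$, parametrized by its leaf coordinate centered at that point. This gives a $C^1$ map $\Sigma\times B''_s\to M$ with invertible differential at the origin, which is the required flow box. Such boxes are compatible because their plaques have the same tangent spaces.
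\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(a) Choose a smooth decreasing function $b>0$ on $[0,\infty)$ with $b,b'\to0$ at infinity and
\[
 b(t)\ge\max\bigl\{\gamma(e^{-t/2})^{1/2},\,t^{-1/2}\bigr\}\quad\text{for large }t.
\]
One obtains such a $b$ by mollifying and translating a decreasing majorant. Let $B(t)=\int_0^tb$, and put $f(\zeta)=\bar\zeta^2B(t)$ with $t=\log|\zeta|^{-2}$. Then
\[
 f_{\bar\zeta}=\bar\zeta\,(2B-b),\qquad f_{\zeta\bar\zeta}=-(\bar\zeta/\zeta)(2b-b').
\]
So $f$ is $C^1$ near $0$ and has continuous Laplacian. The function
\[
 u=2\re\bigl(z_1\bar z_2+wf(z_2)\bigr)
\]
has a continuous Levi form with $\det g=-1$, which annihilates $\partial_w-f_{\bar\zeta}(z_2)\partial_{z_1}$. Its rank is therefore two, and
\[
 v=(-f_{\bar\zeta}(z_2),0),\qquad h_\xi(w)=(\xi_1-wf_{\bar\zeta}(\xi_2),\ \xi_2).
\]
Since $B(t)\ge tb(t)$, we have $|f_{\bar\zeta}|\ge|\zeta|\,t\,b(t)$ for small $\zeta$. Both assertions follow from the choice of $b$.

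(b) Near $0\in\R^2$, let $p(x,t)\in C^{k,\alpha}$ solve $x=p+t\varphi(p)$. Let $\psi'=\varphi$, and put $U=xp-p^2/2-t\psi(p)$. Then $U_x=p$ and $U_t=-\psi(p)$, so $U\in C^{k+1,\alpha}$. Since $p_t=-\varphi(p)p_x$, the Levi form of $u(z,w)=U(\re z,\re w)$ is
\[
 \tfrac14\,p_x\,|\dot z-\varphi(p)\dot w|^2,\qquad p_x>0 .
\]
Hence $v=\varphi(p)$. On the line $z=\xi+w\varphi(\re\xi)$ we have $p=\re\xi$, so these lines are the leaves.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ai} R. A. Airapetyan, \emph{Extension of CR-functions from piecewise smooth CR-manifolds}, Math. USSR-Sb. \textbf{62} (1989), 111--120.

\bibitem{BB} E. Bedford and D. Burns, \emph{Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{6} (1979), 381--414.

\bibitem{BK} E. Bedford and M. Kalka, \emph{Foliations and complex Monge--Amp\`ere equations}, Comm. Pure Appl. Math. \textbf{30} (1977), 543--571.

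\bibitem{Bu} D. Burns, \emph{Curvatures of Monge--Amp\`ere foliations and parabolic manifolds}, Ann. of Math. (2) \textbf{115} (1982), 349--373.

\bibitem{Du} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. \textbf{20} (2010), 398--415.

\bibitem{DG} R. Dujardin and V. Guedj, \emph{Geometric properties of maximal psh functions}, in Complex Monge--Amp\`ere Equations and Geodesics in the Space of K\"ahler Metrics, Lecture Notes in Math. 2038, Springer, 2012, 33--52.

\bibitem{Fr} M. Freeman, \emph{Local complex foliation of real submanifolds}, Math. Ann. \textbf{209} (1974), 1--30.

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{So} F. Sommer, \emph{Komplex-analytische Bl\"atterung reeller Hyperfl\"achen im $\C^n$}, Math. Ann. \textbf{137} (1959), 392--411.

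\bibitem{YY} Y. Yang and Z. You, \emph{Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions}, arXiv:2610.28262.

\bibitem{Yao} L. Yao, \emph{The Frobenius theorem for log-Lipschitz subbundles}, arXiv:2004.07288.

\bibitem{Yu} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}

\end{document}
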